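# Belief propagation is not optimal among efficient algorithms for the sparse stochastic block model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Decelle, Krzakala, Moore and Zdeborová derived the phase diagram of the sparse stochastic block model with the cavity method. They conjectured that no polynomial-time algorithm achieves a larger overlap than the one this method predicts for belief propagation (BP). We disprove the conjecture for the general model. For every $\varepsilon>0$ we construct undirected block models with $q$ groups of equal size and a common average degree $c$, where $c$ depends only on $\varepsilon$ and $q$ is an arbitrarily large constant. In these models BP has overlap $O(1/q)$, even with a vanishing fraction of revealed labels, while a cubic-time algorithm has overlap at least $1-\varepsilon$. The algorithm also detects groups that polynomials of linear degree cannot reliably detect. It solves linear equations over a finite field, after identifying them without error from the unlabeled graph. The construction requires some affinities to be zero.

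## I. INTRODUCTION

In the stochastic block model each node of a network belongs to a hidden group, and the probability of an edge depends on the groups of its endpoints. When the average degree is bounded, some nodes are always misclassified. One then asks how large an overlap with the hidden assignment can be achieved, and how much of it can be achieved in polynomial time.

Decelle, Krzakala, Moore and Zdeborová [1] proposed answers to both questions in terms of the fixed points of belief propagation. The fixed point of lowest free energy gives the optimal overlap. The fixed point reached from an uninformative start gives the best overlap of any efficient algorithm. Where the two differ, optimal inference was predicted to take exponential time. We call the algorithmic half of this picture the *BP optimality conjecture*. It has been proved in important cases where the two fixed points coincide, and lower bounds for restricted classes of algorithms support it elsewhere.

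In this paper we show that the conjecture is false for general affinity matrices, and by almost the largest possible margin. In our models BP labels correctly at most a constant multiple of the fraction $1/q$ obtained by guessing. A polynomial-time algorithm labels correctly all but an arbitrarily small fraction of the nodes. The models are undirected and *factorized*, meaning that all groups have the same average degree. Their parameters do not depend on the size of the graph.

The result has two limits. Our algorithm relies on zeros in the affinity matrix, so it does not contradict the conjecture restricted to noise-tolerant algorithms. Our models also lie above the Kesten–Stigum threshold, so they do not decide whether a positive overlap can be found efficiently below it.

Section II defines the models, states the results and compares them with earlier work. Section III solves the cavity equations and bounds the overlap of BP. Section IV presents and analyzes the algorithm. Section V treats the detection of the groups by low-degree polynomials.

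## II. A BLOCK MODEL WITH HIDDEN LINEAR CONSTRAINTS

### A. Definition of the model

The node set $V$ has size $N$. Each node $i$ receives an independent label $\sigma_i$, uniform among $q$ groups. Given the labels, each pair $\{i,k\}$ is an edge of $G$ independently with probability $c_{\sigma_i\sigma_k}/N$. As in [1], the overlap of an estimate $\hat\sigma$ is

$$
Q=\max_\pi\frac{\frac1N\#\{i:\pi(\hat\sigma_i)=\sigma_i\}-1/q}{1-1/q}, \tag{1}
$$

where $\pi$ ranges over permutations of the groups. All parameters are fixed as $N\to\infty$, and "w.h.p." means with probability tending to one.

Choose an integer $m\ge3$, put $L=8m+4$, and choose a number $\Delta\ge L$ and a prime $p>m$. A label is a pair $\sigma_i=(t_i,x_i)$, consisting of a *type* $t_i\in\mathbb Z_L$ and a *position* $x_i\in\mathbb F_p^2$. Thus $q=Lp^2$. For each *direction* $j=1,\dots,m$, let $\phi_j(x)=x^{(1)}+jx^{(2)}$. The affinities are

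$$
c_{(t,x),(s,y)}=\begin{cases}
L\Delta & \text{if } s-t=\pm1,\\
Lp/4 & \text{if } s-t=\pm4j \text{ and } \phi_j(x)=\phi_j(y),\quad 1\le j\le m,\\
0&\text{otherwise.}
\end{cases} \tag{2}
$$

The residues $\pm4j$ are the $2m$ distinct nonzero multiples of $4$ in $\mathbb Z_L$, so this is well defined and symmetric.

We call edges of the first kind *anchor edges* and edges of the second kind *$j$-edges*. Whatever its label, a node has on average $2\Delta$ anchor edges and $1/2$ of a $j$-edge for each $j$. The model is therefore factorized, with average degree

$$
c=2\Delta+m/2 ,
$$

which does not depend on $p$.

Call two types *compatible* if they differ by $\pm1$ or by some $\pm4j$. Edges join only compatible types. We use two properties.

**(P1)** Any two of the forms $\phi_j$ determine a point of $\mathbb F_p^2$.

**(P2)** The only type compatible with both $t+1$ and $t-1$ is $t$.

The first holds because $p>m$. For the second, suppose that $s$ is compatible with both. The differences $s-t-1$ and $s-t+1$ are two apart and $4$ divides $L$, so if one were a multiple of $4$, the other would be $2$ modulo $4$. Hence both are $\pm1$, and since $L>4$ this forces $s=t$.

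### B. Statement of the results

Our first theorem concerns inference from the graph and the parameters alone.

**Theorem 1.** *For every $\varepsilon\in(0,1)$ there are $m$ and $\Delta$ such that, for every prime $p>m$, the algorithm of Section IV uses $O(N^3)$ arithmetic operations and w.h.p. achieves $Q\ge1-\varepsilon$ in the model (2).*

In the cavity method, the overlap of BP is that of the fixed point reached from an infinitesimal bias towards the truth [12]. A standard way to make this precise is to reveal the labels of a fraction $\delta$ of the nodes and then let $\delta\to0$ [27]. We give BP more than this. The *side information* consists of the types of all nodes and the positions of a set of *seeds*, which contains each node independently with probability $\delta$.

We also allow independent random *marks* on nodes and directed edges, drawn from a fixed finite set. An *$r$-local rule* labels each node by a function of the isomorphism class of its radius-$r$ neighborhood, including the side information and marks there.

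**Theorem 2.** *Let $0<\delta\le(100m^2Lp)^{-1}$ and put*

$$
Q_\delta=\frac{L-1}{q-1}+11m\delta .
$$

*(a) Run the cavity equations (3) on $G$ with the side information, starting from the prior conditioned on that information. After any number of updates, which may depend on $N$, marginalization gives $Q\le Q_\delta$ w.h.p.*

*(b) For each fixed $r$, w.h.p. all $r$-local rules simultaneously have $Q\le Q_\delta$.*

In (b) the rule may be chosen after seeing the graph, and it may ignore the side information. It therefore covers any bounded number of parallel BP iterations from random initial messages of fixed precision, with the external field and the parameters updated in any way. We make no claim about the trajectory from random messages over an unbounded number of iterations.

Now fix $m$ and $\Delta$ as in Theorem 1, take $p$ large, and let $\delta\to0$.

**Corollary.** *For every $\varepsilon>0$ there is a factorized block model, with a constant number of equal groups and constant average degree, in which the cavity prediction for BP is $Q\le\varepsilon$ and a polynomial-time algorithm achieves $Q\ge1-\varepsilon$.*

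The same separation appears when one tries to learn the number of groups. Let $\mathbb P$ be the law of $G$ under (2). Let $\mathbb P_0$ be the law of the model with only $L$ groups obtained by averaging (2) over positions. Its affinities are $L\Delta$ for $s-t=\pm1$, $L/4$ for $s-t=\pm4j$, and zero otherwise.

**Theorem 3.** *There are constants $\gamma,C>0$ such that, for large $N$, every real polynomial $f$ of degree at most $\gamma N$ in the entries of the adjacency matrix satisfies*

$$
|\mathbb E f-\mathbb E_0 f|\le C\sqrt{\operatorname{Var}_0 f}.
$$

*For the parameters of Theorem 1, a test using $O(N^3)$ operations nevertheless distinguishes $\mathbb P$ from $\mathbb P_0$ with error tending to zero.*

### C. Contribution and relation to earlier work

Much of the picture in [1] is now rigorous. A positive overlap can be found efficiently above the Kesten–Stigum threshold [2–5]. The information-theoretic threshold is known for two symmetric groups [2], for disassortative symmetric models [6], for three and four groups at large degree [7], and recently for three groups at every degree [8]. BP with a suitable initialization is optimal for two symmetric groups [9, 10], and for more groups when the signal is strong [11].

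Ricci-Tersenghi, Semerjian and Zdeborová [12] added *hybrid-hard* phases to the diagram. There BP has positive but suboptimal overlap, and they raise as an open question whether efficient algorithms can do better. Our models lie in such a phase.

The main evidence for hardness comes from low-degree polynomials [13–16]. Chin, Mossel, Sohn and Wein [17] beat the Kesten–Stigum threshold in polynomial time, but with $q\gg\sqrt N$, where the predictions of [1] do not apply. Mao [20] disproved the general polynomial-time low-degree conjecture, even with noise, using specially constructed graph distributions. We know of no earlier block model with fixed parameters in which an efficient algorithm beats the cavity prediction for BP.

The closest precedent is planted XORSAT, where Gaussian elimination succeeds although BP fails. It is the standard exception to the optimality of message passing, and the reason that noise tolerance is often added to such conjectures [18, 19]. We use the same mechanism. In XORSAT, however, the equations are part of the input, whereas a block model supplies a single symmetric relation and no edge labels.

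This difference is a real obstacle. Let $H$ be the graph on the groups that joins $a$ and $b$ when $c_{ab}>0$. For (2), $H$ is connected and contains the triangle $(t,x),(t+4,x),(t+8,x)$. An identity $f(a)=g(b)$ valid on all edges of $H$ therefore forces $f$ and $g$ to be constant. Moreover, deciding whether a graph has a labeling of positive likelihood is NP-complete [21]. In our model the equations become readable only once the types are known. At bounded degree the types cannot all be recovered, and one wrong equation can destroy the planted solution. The work lies in extracting a large error-free system while keeping it out of the reach of BP.

Several ingredients are borrowed. Encoding many relations in a single graph is familiar from worst-case constraint satisfaction [22]. Our equations are a finite-field version of direction networks [23], and their first-order behavior parallels rigidity percolation [24]. The pruning step follows Alon and Kahale [25]. Lemma 5 is a sample-compression argument [26]. The calculation in Section V follows the method of [13, 14].

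## III. THE CAVITY METHOD AND THE OVERLAP OF BELIEF PROPAGATION

In this section and the next we condition on the labels when convenient. We assume that every group has $(1+o(1))N/q$ nodes, which holds w.h.p. A *candidate* in direction $j$ is a pair $\{i,k\}$ with $t_i-t_k=\pm4j$ and $\phi_j(x_i)=\phi_j(x_k)$. Each candidate is an edge independently with probability

$$
\zeta=\frac{Lp}{4N}.
$$

### A. Cavity equations

Let $I_i(a)$ be the indicator that label $a$ agrees with the side information at $i$. In the thermodynamic limit the external field of [1] equals $c$ for every label, so it drops out. The cavity equations are

$$
\psi_a^{i\to k}\propto I_i(a)\prod_{l\in\partial i\setminus k}\ \sum_b c_{ab}\,\psi_b^{l\to i}. \tag{3}
$$

The marginal $\psi^i$ is given by the same product over all of $\partial i$. Marginalization chooses a label maximizing $\psi^i$, with ties broken independently at random.

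For our model these equations reduce to a percolation process. Let $\mathcal K$ be the smallest set of pairs $(i,j)$, read as "$\phi_j(x_i)$ is known", with the following properties.

1. If $i$ is a seed, then $(i,j)\in\mathcal K$ for all $j$.
2. If $(i,j)\in\mathcal K$ and $\{i,k\}$ is a $j$-edge, then $(k,j)\in\mathcal K$.
3. If $(i,j)\in\mathcal K$ for two different $j$, then $(i,j)\in\mathcal K$ for all $j$.

Call a node *touched* if it occurs in $\mathcal K$.

We claim that, at all times, each message from $i$ and the marginal at $i$ are supported on the type $t_i$ and are uniform on a set of positions of the form

$$
\{y:\phi_j(y)=\phi_j(x_i)\text{ for all }j\in J\},\qquad J\subseteq\{j:(i,j)\in\mathcal K\}. \tag{4}
$$

This is true initially. In an update, an anchor edge contributes a factor that does not depend on the position. A $j$-edge from $l$ contributes the distribution of $\phi_j$ under $\psi^{l\to i}$. By induction and (P1), this distribution is either uniform or a point mass at $\phi_j(x_l)=\phi_j(x_i)$. The second case requires $(l,j)\in\mathcal K$, and then $(i,j)\in\mathcal K$ as well. This proves the claim. In particular, **an untouched node has a uniform marginal on the $p^2$ positions.**

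The fixed points can now be read off on the limiting Poisson tree. Let $u$ be the probability that a message along a $j$-edge determines $\phi_j$. A node receives a Poisson$(u/2)$ number of such messages in each direction. Unless it is a seed, its own message is uninformative exactly when it receives none in direction $j$ and receives some in at most one other direction. Hence $u$ evolves by $u\mapsto\delta+(1-\delta)F(u)$, where

$$
F(u)=1-e^{-mu/2}\left[1+(m-1)(e^{u/2}-1)\right].
$$

We have $F(0)=0$ and $F'(0)=1/2$, so the fixed point with no information about positions is stable for every $m$. Since $F$ is increasing and $F(1/2)\to1$ as $m\to\infty$, the planted initialization reaches a second fixed point, close to $u=1$, when $m$ is large.

### B. Spread of the side information

The next lemma shows that this stability persists on the finite graph for all time.

**Lemma 1.** *If $0<\delta\le(100m^2Lp)^{-1}$, then w.h.p. at most $10m\delta N$ nodes are touched.*

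*Proof.* Put $N_*=10m\delta N$. Condition on the seeds, of which there are w.h.p. at most $2\delta N$, and start with the pairs given by rule 1. At each step take an unprocessed pair $(i,j)$ in the current set $\mathcal K$, and reveal the $j$-edges from $i$ to nodes $k$ with $(k,j)\notin\mathcal K$. For each edge found, add $(k,j)$ and apply rule 3 at $k$. Stop when all pairs have been processed or when $|\mathcal K|>N_*$. There are at most $N_*$ steps.

No candidate is examined twice, since an earlier examination of $\{i,k\}$ would require $(k,j)\in\mathcal K$. An edge to an untouched node adds one pair, and an edge to a touched node adds at most $m$. The conditional mean of the number of pairs added in a step is therefore at most

$$
\tfrac12+o(1)+m\zeta N_*\le0.55 ,
$$

and its conditional variance is bounded. By Doob's maximal inequality, w.h.p. throughout the process

$$
|\mathcal K|\le 2m\delta N+0.55N_*+o(N)<N_* .
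$$

Thus the process stops because all pairs have been processed, and it has then found all of $\mathcal K$. ∎

### C. Overlap of belief propagation and of local rules

*Proof of Theorem 2.* (a) By (4), the untouched nodes receive independent uniform guesses among the $p^2$ labels of their type. For a fixed permutation $\pi$, each guess is correct with probability at most $p^{-2}$. There are only $q!$ permutations. By Lemma 1, w.h.p. the fraction of correct labels under every $\pi$ is at most

$$
p^{-2}+10m\delta+o(1). \tag{5}
$$

Since $p^{-2}=L/q$, substitution in (1) gives $Q\le Q_\delta$.

(b) We use the local convergence of the sparse block model [28]. The empirical distribution of labeled radius-$r$ neighborhoods converges in probability to the law of the first $r$ generations of a branching process. In this process the root has a uniform label, and a node with label $a$ has Poisson$(c_{ab}/q)$ children with label $b$. The same holds with independent marks and seed indicators attached. The set of marked neighborhoods is countable, so the convergence holds in total variation. Uniformly over all rules and permutations, the fraction of correct labels is therefore at most the Bayes accuracy on the tree plus $o(1)$.

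All groups have the same average degree, so the posterior on the tree is proportional to $\prod_iI_i(\sigma_i)\prod_{\{i,k\}}c_{\sigma_i\sigma_k}$, with the second product over edges. Equations (3) compute its marginals exactly. By (4), the position of the root is uniform unless the root is touched by the process run inside its neighborhood. In $G$, a node touched inside its neighborhood is also touched in the whole graph. Lemma 1 and local convergence thus bound the probability of this event by $10m\delta$. This gives (5) again. ∎

## IV. INFERENCE BY GAUSSIAN ELIMINATION

### A. The algorithm

Put $d=L\Delta$ and $\rho=\frac{\Delta}{13}\sqrt{L/N}$. Distances between rows of a matrix are Euclidean.

> **Eliminate**$(G,m,\Delta,p)$
>
> 1. Delete all edges at nodes of degree greater than $d$. Let $A'$ be the resulting adjacency matrix and $\hat A$ its best rank-$L$ approximation.
> 2. Call a node *central* if at least $N/(2L)$ rows of $\hat A$ lie within $2\rho$ of its row. Form clusters by joining central nodes whose rows are within $6\rho$.
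> 3. Join two clusters if $A'$ has more than $\Delta N/(2L)$ edges between them. Number the clusters by $\mathbb Z_L$ along the resulting cycle. Let $\tau_i$ be the number of the cluster of $i$, with $\tau_i=0$ if $i$ is not central.
> 4. Set $U=V$. While some $i\in U$ has, for one of the two signs, fewer than $\Delta/2$ $A'$-neighbors $k\in U$ with $\tau_k=\tau_i\pm1$, remove $i$ from $U$.
> 5. Compute a basis of the space $S$ of all $y\in(\mathbb F_p^2)^U$ such that $\phi_j(y_i)=\phi_j(y_k)$ for every edge $\{i,k\}$ of $G$ inside $U$ with $\tau_i-\tau_k=\pm4j$.
> 6. For $i,k\in U$, write $i\sim k$ if $\tau_i=\tau_k$ and $y_i=y_k$ for all $y\in S$. Give distinct labels to the classes of $\sim$ with more than $2N/(3q)$ nodes. Label the other nodes arbitrarily.

If a step cannot be carried out, the output is arbitrary. Each step takes $O(N^3)$ operations. An approximate singular value decomposition suffices in step 1, since it changes only the constant $C_0$ below.

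### B. Approximate recovery of the types

Let $M$ be the expected adjacency matrix of the anchor edges, so that $M_{ik}=(d/N)\,\mathbf 1\{t_i-t_k=\pm1\}$. Write $V_t$ for the set of nodes of type $t$.

We use a theorem of Le, Levina and Vershynin [29, Theorem 2.1]. Consider a graph on $N$ nodes with independent edges, adjacency matrix $A$ and largest edge probability $d/N$. With probability at least $1-1/N$, the following holds for every set of at most $10N/d$ nodes. If the weights of the edges at these nodes are reduced arbitrarily, and the resulting graph has maximum degree $d'$, then its adjacency matrix is within $C(\sqrt d+\sqrt{d'})$ of $\mathbb EA$ in operator norm. Here $C$ is an absolute constant.

We apply this only to the anchor edges, because the other affinities grow with $p$.

**Lemma 2.** *There is an absolute constant $C_0\ge1$ such that w.h.p. $\|A'-M\|\le\theta:=C_0L\sqrt\Delta$.*

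*Proof.* Expected degrees are at most $3\Delta$, so a node has degree greater than $d$ with probability at most $(3e/L)^d\le2^{-d}$. The number of such nodes has variance $O(N)$, and is therefore w.h.p. at most $10N/d$. By the quoted theorem, the anchor part of $A'$ is within $2C\sqrt d$ of $M$.

Next consider the graph of $j$-edges for one $j$. Its expected degrees are at most $0.6$. A component with two or more cycles contains a path together with two further edges among the nodes of that path. The expected number of such configurations is at most

$$
\sum_\ell N\,(0.6)^{\ell-1}\ell^4\zeta^2=O(1/N).
$$

So w.h.p. every component has at most one cycle, and the $j$-edges can be oriented with all out-degrees at most one.

Doing this for every $j$, we write the remaining part of $A'$ as $B+B^{\mathsf T}$, where $B\ge0$ has row sums at most $m$ and column sums at most $d$. Then $\|B\|\le\sqrt{md}\le L\sqrt\Delta$, and the lemma follows. ∎

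Put

$$
\kappa=\frac{\theta^2}{\Delta^2}=\frac{C_0^2L^2}{\Delta},\qquad k_0=\lceil1400\,\kappa N\rceil .
$$

From now on $\Delta$ is so large that $\kappa L\le10^{-6}$, which gives $k_0\le0.0015N/L$. The next two lemmas are deterministic consequences of $\|A'-M\|\le\theta$ for large $N$.

**Lemma 3.** *Steps 2 and 3 produce a cycle of $L$ clusters. After a rotation or reflection of the numbering, $\tau_i=t_i$ for all but $1352\,\kappa N$ nodes.*

*Proof.* Since $M$ has rank at most $L$, we have $\|\hat A-M\|\le2\theta$ and hence $\|\hat A-M\|_F^2\le8L\theta^2$. Let $\mu_t$ be the row of $M$ shared by the nodes of type $t$. For $s\ne t$, the sets $\{t\pm1\}$ and $\{s\pm1\}$ differ in at least two types, so

$$
\|\mu_t-\mu_s\|^2\ge(2-o(1))\,L\Delta^2/N\ge(13\rho)^2 .
$$

Call $i$ *bad* if its row of $\hat A$ is farther than $\rho$ from $\mu_{t_i}$, and *good* otherwise. There are at most $8L\theta^2/\rho^2=1352\,\kappa N$ bad nodes.

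Every good node is central. The row of any central node is within $2\rho$ of a good row, and hence within $3\rho$ of a unique $\mu_t$. Two central rows near the same $\mu_t$ are at most $6\rho$ apart, and two near different ones are at least $7\rho$ apart. Step 2 therefore produces $L$ clusters $C_t$. Each contains all good nodes of type $t$ and otherwise only bad nodes.

For $s\ne t$, the quantity $\mathbf 1_{C_t}^{\mathsf T}M\mathbf 1_{C_s}$ is at least $0.98\,\Delta N/L$ if $s-t=\pm1$, and at most $0.01\,\Delta N/L$ otherwise. Replacing $M$ by $A'$ changes it by at most $\theta\sqrt{|C_t||C_s|}\le0.01\,\Delta N/L$. So step 3 finds the cycle of types. ∎

Steps 4 to 6 are unchanged by a rotation or reflection of $\tau$. We may therefore assume that the numbering is the correct one.

### C. Removing every error

**Lemma 4.** *The set $U$ produced by step 4 satisfies $\tau_i=t_i$ for every $i\in U$, and $|V\setminus U|\le2k_0$.*

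*Proof.* If $|X|\le k_0$ and $|Y|\le2|X|$, then

$$
\mathbf 1_X^{\mathsf T}A'\mathbf 1_Y\le\frac dN|X||Y|+\theta\sqrt{|X||Y|}\le\Delta|X|\left(\frac{2Lk_0}N+\sqrt{2\kappa}\right)\le0.01\,\Delta|X| . \tag{6}
$$

Let $W=\{i\in U:\tau_i\ne t_i\}$ and take $i\in W$. By (P2), one of the two types $\tau_i\pm1$ is not compatible with $t_i$. Since $i$ survived, it has at least $\Delta/2$ neighbors in $U$ to which $\tau$ assigns that type. None of them can truly have that type, so all of them belong to $W$. Hence $\mathbf 1_W^{\mathsf T}A'\mathbf 1_W\ge\Delta|W|/2$. Lemma 3 gives $|W|\le k_0$, so (6) forces $W=\emptyset$.

For the size bound, call $i$ *deficient* if it has fewer than $3\Delta/4$ $A'$-neighbors in $V_s$ for one of the types $s=t_i\pm1$. The $i$th entry of $(A'-M)\mathbf 1_{V_s}$ then has absolute value at least $\Delta/5$. The number of deficient nodes is therefore at most $\sum_s25\,\theta^2|V_s|/\Delta^2=25\kappa N$. Let $X_0$ consist of the deficient nodes and the nodes with $\tau_i\ne t_i$. Then $|X_0|\le k_0$.

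Suppose that step 4 removes at least $k_0$ nodes outside $X_0$, and let $X$ be the first $k_0$ of them. When $i\in X$ is removed, more than $\Delta/4$ of its neighbors have a wrong value of $\tau$ or have already been removed. These neighbors lie in $Y=X_0\cup X$. Thus $\mathbf 1_X^{\mathsf T}A'\mathbf 1_Y\ge\Delta|X|/4$, contradicting (6). ∎

Every equation used in step 5 is now known to be correct, so the true positions on $U$ form an element of $S$. It follows that

$$
i\sim k\quad\Longrightarrow\quad\sigma_i=\sigma_k . \tag{7}
$$

### D. Recovering the groups

It remains to show that the classes of $\sim$ are large. To a candidate $\{i,k\}$ in direction $j$ we attach the linear form $y\mapsto\phi_j(y_i)-\phi_j(y_k)$ on $(\mathbb F_p^2)^V$. A candidate inside a set $U$ is *implied in $U$* if its form lies in the span of the forms of the candidates inside $U$ that are edges. The set found by the algorithm depends on the graph, so we need a bound that holds for all $U$ at once.

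**Lemma 5.** *Let $\beta=2\log m+2$. W.h.p., for every $U\subseteq V$, at most $\beta N/\zeta$ candidates inside $U$ are not implied in $U$.*

*Proof.* For a set $U$ of nodes and a set $\mathcal B$ of candidates, let $\mathcal F(U,\mathcal B)$ be the set of candidates inside $U$ whose forms lie outside the span of the forms of $\mathcal B$. It is disjoint from $\mathcal B$.

If the conclusion fails for $U$, choose a basis $\mathcal B$ among the candidate edges inside $U$. Then $|\mathcal B|\le2N$, every member of $\mathcal B$ is an edge, no member of $\mathcal F(U,\mathcal B)$ is an edge, and $|\mathcal F(U,\mathcal B)|>\beta N/\zeta$. For fixed $U$ and $\mathcal B$ this has probability at most $\zeta^{|\mathcal B|}e^{-\beta N}$.

Let $\lambda$ be $\zeta$ times the number of candidates. Then $\lambda=(1+o(1))mN/4\le mN/3$, and

$$
\sum_{|\mathcal B|\le2N}\zeta^{|\mathcal B|}\le\sum_{\ell\le2N}\frac{\lambda^\ell}{\ell!}\le m^{2N}e^{\lambda/m}\le m^{2N}e^{N/3}.
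$$

Summing also over the $2^N$ sets $U$ bounds the failure probability by $\exp[N(\log2+\tfrac13-2)]$, which tends to zero. ∎

Counting bases rather than solutions is what makes this bound, and hence the required degree, independent of $p$.

*Proof of Theorem 1.* Let $U$ be the set produced by step 4. Each node $i$ has $2m$ *slots*, one for each type $s=t_i\pm4j$. The *partners* of $i$ in that slot are the nodes $k\in V_s$ with $\phi_j(x_k)=\phi_j(x_i)$. This set depends only on the group of $i$. Its size is $(1+o(1))\nu$, where $\nu=N/(Lp)=1/(4\zeta)$.

For $i\in U$, call a partner $k$ *defective* if $k\notin U$ or if $\{i,k\}$ is not implied in $U$. By Lemma 5, the number of ordered pairs $(i,k)$ of this kind is at most

$$
8\beta N\nu+(1+o(1))\,2m\nu\,|V\setminus U| .
$$

A slot is *sound* if fewer than half of its partners are defective. A node of $U$ is *solid* if it has at least $m+2$ sound slots. Any other node of $U$ has at least $m-1$ unsound slots, and hence at least $(1-o(1))(m-1)\nu/2$ defective partners. Using $m\ge3$ and Lemma 4, the number of nodes of $V$ that are not solid is at most

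$$
\frac{25\beta}{m}N+8\,|V\setminus U|\le\varepsilon'N,\qquad\text{where }\ \varepsilon'=\frac{25\beta}m+23000\,\kappa . \tag{8}
$$

Let $i$ and $i'$ be solid nodes of the same group. They have at least four sound slots in common, and these involve at least two directions. In a common sound slot of direction $j$, some partner $k$ is defective for neither node. Every $y\in S$ then satisfies

$$
\phi_j(y_i)=\phi_j(y_k)=\phi_j(y_{i'}).
$$

As this holds for two directions, (P1) gives $y_i=y_{i'}$. So the solid nodes of each group lie in a single class of $\sim$.

By (7), each class lies within one group. The classes retained in step 6 each contain more than half of a group, so they lie in distinct groups. One permutation therefore makes all their labels correct.

If more than $2N/(3q)$ nodes of a group are solid, all its solid nodes are labeled correctly. In any other group, at least a fraction $1/3-o(1)$ of the nodes are not solid. The total number of errors is thus at most $4\varepsilon'N$, and $Q\ge1-5\varepsilon'$.

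Finally, choose $m$ so that $25\beta/m\le\varepsilon/10$. Then choose $\Delta$ so that $\kappa L\le10^{-6}$ and $23000\,\kappa\le\varepsilon/10$. Neither choice involves $p$. ∎

## V. DETECTING THE NUMBER OF GROUPS

We now prove the two assertions of Theorem 3.

### A. A polynomial-time test

Run the algorithm, and declare that the graph comes from $\mathbb P_0$ if some class of $\sim$ has at least $N/(2L)$ nodes. Under $\mathbb P$, (7) shows that w.h.p. every class has at most $(1+o(1))N/(Lp^2)$ nodes, so the test is correct.

Lemmas 2 to 4 hold under $\mathbb P_0$ with the same proofs. They use only the law of the anchor edges, the forbidden pairs of types, and the fact that $j$-edges have probability $O(1/N)$ and mean degree $1/2+o(1)$.

Section IV D also applies, with all pairs of types differing by $\pm4j$ as candidates, $\zeta=L/(4N)$ and $\nu=N/L$. The partners of a node now depend only on its type, so all solid nodes of one type lie in one class. By (8), w.h.p. some class has at least $(1-\varepsilon')N/L\ge N/(2L)$ nodes, and the test is again correct.

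### B. Low-degree polynomials

Let $D=\lfloor\gamma N\rfloor$ and $w=L/(4N)$. Condition on the vector $\mathbf t$ of types, which has the same law in both models. Under $\mathbb P_0$ the edges are then independent. Products of at most $D$ distinct standardized edge indicators form an orthonormal basis for the polynomials of degree at most $D$. A product that involves an anchor pair has mean zero under $\mathbb P$ as well.

For a pair $e=\{i,k\}$ with $t_i-t_k=\pm4j$, put

$$
g_e(x)=p\,\mathbf 1\{\phi_j(x_i)=\phi_j(x_k)\}-1=\sum_{\xi\in\mathbb F_p\setminus\{0\}}\omega^{\xi\phi_j(x_i-x_k)},
$$

where $\omega$ is a primitive complex $p$th root of unity. Under $\mathbb P$, given the positions, the standardized indicator of $e$ has mean $\sqrt{w/(1-w)}\,g_e(x)$. The Cauchy–Schwarz inequality gives

$$
\mathbb E[f\mid\mathbf t]^2\le\Gamma(\mathbf t)\,\mathbb E_0[f^2\mid\mathbf t],\qquad
\Gamma(\mathbf t)=\sum_{|\mathcal F|\le D}\Big(\frac w{1-w}\Big)^{|\mathcal F|}\Big(\mathbb E_x\prod_{e\in\mathcal F}g_e(x)\Big)^2 ,
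$$

where $\mathcal F$ ranges over sets of such pairs. It suffices to prove that $\mathbb E\,\Gamma(\mathbf t)\le C^2$. A second use of Cauchy–Schwarz then gives $|\mathbb Ef|\le C(\mathbb E_0f^2)^{1/2}$, which we apply to $f-\mathbb E_0f$.

Let $x'$ be an independent copy of $x$ and put $R=\frac w{1-w}\sum_eg_e(x)g_e(x')$. Every monomial in a power of $R$ has nonnegative expectation, because that expectation is a positive multiple of a square. Hence

$$
\Gamma(\mathbf t)\le\mathbb E_{x,x'}\sum_{\ell\le D}\frac{R^\ell}{\ell!}. \tag{9}
$$

For a character $\chi$ of $\mathbb F_p^4$, define

$$
Z_{t,\chi}=\sum_{i\in V_t}\chi(x_i,x_i'),\qquad T=\sum_t\frac1{|V_t|}\sum_{\chi\ne1}|Z_{t,\chi}|^2 .
$$

Let $\mathcal X_j$ be the set of characters $\omega^{\xi\phi_j(x)+\xi'\phi_j(x')}$ with $\xi,\xi'\ne0$. Then

$$
R=\frac w{1-w}\sum_{j=1}^m\sum_{\chi\in\mathcal X_j}\sum_{t\in\mathbb Z_L}Z_{t,\chi}\,\overline{Z_{t+4j,\chi}} .
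$$

The sets $\mathcal X_j$ are disjoint by (P1). Call $\mathbf t$ *balanced* if every $|V_t|$ lies between $0.9N/L$ and $1.1N/L$. For balanced $\mathbf t$ and large $N$, Cauchy–Schwarz in $t$ gives

$$
|R|\le\frac w{1-w}\max_t|V_t|\cdot T\le0.3\,T .
$$

We next bound the tail of $T$. Associate with $i\in V_t$ the vector $Y_i\in\mathbb R^{Lp^4}$ whose block $t$ equals $p^2|V_t|^{-1/2}(\mathbf e_{(x_i,x_i')}-p^{-4}\mathbf 1)$ and whose other blocks vanish. By Parseval's identity, $T=\|\sum_iY_i\|^2$. The $Y_i$ are independent and centered, they have norm $O(N^{-1/2})$, and their sum has covariance at most the identity.

Choose a finite set of unit vectors such that every unit vector has inner product at least $0.95$ with one of them. Applying Bernstein's inequality in each of these directions gives constants $C_1,\gamma_0>0$ such that, for balanced $\mathbf t$,

$$
\Pr(T\ge s\mid\mathbf t)\le C_1\exp\left(-\frac{0.95^2\,s}{2+O(\sqrt{s/N})}\right)\le C_1e^{-0.4s},\qquad0\le s\le\gamma_0N .
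$$

The event that $\mathbf t$ is balanced and $T\le\gamma_0N$ therefore contributes at most

$$
1+\int_0^{\gamma_0N}0.3\,e^{0.3s}\,C_1e^{-0.4s}\,ds\le1+3C_1
$$

to the expectation of the right side of (9).

The complementary event has probability at most $e^{-\gamma_1N}$ for some $\gamma_1>0$ that does not depend on $\gamma$. We always have $|R|\le C_2N$ for a constant $C_2$. For $\gamma\le1$ it follows that

$$
\sum_{\ell\le D}\frac{|R|^\ell}{\ell!}\le\gamma^{-D}e^{\gamma|R|}\le\exp\big[N\big(\gamma\log(1/\gamma)+C_2\gamma\big)\big].
$$

When $\gamma$ is small enough, the complementary event contributes $o(1)$. This bounds $\mathbb E\,\Gamma(\mathbf t)$ and completes the proof of Theorem 3. ∎

## VI. CONCLUSIONS

We have constructed sparse block models with fixed parameters in which the cavity method predicts an algorithmic overlap of order $1/q$, while an overlap close to one is reachable in polynomial time. Local rules are subject to the same bound as BP, and polynomials of linear degree cannot reliably detect the finer groups. The fixed point that BP reaches therefore does not determine the polynomial-time limit of inference in the general block model.

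The mechanism has two stages. Zeros in the affinity matrix allow a coarse partition to be recovered without error on most of the graph. That partition then acts as a set of edge labels, which reveal a linear system for the fine partition.

Two forms of the conjecture of [1] remain open. One is that BP is optimal among efficient algorithms when all affinities are positive. The other is that, in a factorized model below the Kesten–Stigum threshold, no efficient algorithm achieves a positive overlap. It would also be interesting to find the smallest number of groups for which BP can be beaten, since we have made no attempt to optimize the constants.
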